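\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\cO{\mathcal O}
\def\W{\mathcal W}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\fk{\mathfrak k}
\def\fb{\mathfrak b}
\def\GL{{\rm GL}}
\def\As{{\rm As}}
\def\tr{{\rm tr}}
\def\bs{\backslash}

\title[Non-vanishing of cohomological Rankin--Selberg twists]{A non-vanishing result for central Rankin--Selberg $L$-values of cohomological cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a CM field, $n\geq 3$, and let $\Pi$ be any cohomological cuspidal automorphic representation of $\GL_n(\A_E)$. We prove that, in every weight interlacing that of $\Pi$, there are infinitely many cohomological cuspidal representations of $\GL_{n-1}(\A_E)$ whose Rankin--Selberg convolution with $\Pi$ has non-zero central value. No self-duality, regularity or local condition is imposed on $\Pi$, and trivial coefficients are allowed. The proof combines an asymptotic formula for periods over $\GL_{n-1}$ of the maximal totally real subfield, whose main terms are Asai $L$-values at $s=1$, with an archimedean test vector that removes all non-cohomological forms from the spectral expansion of these periods.
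\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Pi$ and $\Sigma$ be cohomological cuspidal automorphic representations of $\GL_n$ and $\GL_{n-1}$ over a number field, with interlacing weights. The critical values of their Rankin--Selberg $L$-function are then computed by modular symbols. This is the basis of the algebraicity theorems of Kazhdan--Mazur--Schmidt \cite{KMS}, Grobner--Harris \cite{GH} and Raghuram \cite{Ra}. Two non-vanishing problems accompany these theorems. The first is local, and was solved by Sun \cite{Sun}. The second is global:
\begin{quote}
Given $\Pi$, is there a cohomological cuspidal $\Sigma$ of interlacing weight for which the central value is non-zero?
\end{quote}
For trivial coefficients the centre is the only critical point. Without a positive answer, all cuspidal modular symbols of $\Pi$ could therefore vanish. Over imaginary quadratic fields the same question arises in the work of Prasanna--Venkatesh \cite[\S1.4]{PV}, who would use it to propagate their period prediction by induction on $n$, and who regard it as out of reach of existing methods.

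For $n=2$ the answer is given by a theorem of Rohrlich \cite{Ro}. If $\Pi$ is a base change from a unitary group, non-vanishing twists can be found by restricting automorphic forms to a smaller unitary group, see W.~Zhang \cite{Zh}. For general $\Pi$ there is no such group. Averages over the whole spectrum of $\GL_{n-1}$, as in Jana--Nunes \cite{JN}, do produce non-vanishing twists, but these need not be cohomological. The difficulty is that a tempered cohomological representation of $\GL_{n-1}(\C)$ is a single point in a continuous family of principal series.

In this paper we answer the question for all $n$, all weights and all CM fields.

\subsection{The main results}
Let $E$ be a CM field, $F$ its maximal totally real subfield and $c$ the non-trivial automorphism of $E/F$. We normalize cuspidal representations to be unitary. The archimedean components of a cohomological cuspidal representation $\Pi$ of $\GL_n(\A_E)$ are then induced from characters $(z/|z|)^{a_{v,i}}$, where the integers $a_{v,1}>\dots>a_{v,n}$ have a parity independent of $v$ and $i$. We call $a=(a_{v,i})$ the \emph{type} of $\Pi$, cf.\ \S\ref{s:cusp}. A type $b$ for $\GL_{n-1}$ \emph{interlaces} $a$ if it has the opposite parity and
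$$a_{v,1}>b_{v,1}>a_{v,2}>\dots>b_{v,n-1}>a_{v,n}\qquad\text{for all } v\mid\infty .$$
Such types exist for every $a$. Trivial coefficients correspond to $a_v=(n-1,n-3,\dots,1-n)$ and $b_v=(n-2,n-4,\dots,2-n)$.

\begin{thm}\label{thm:main}
Let $E$ be a CM field and $n\geq3$. Let $\Pi$ be a cohomological cuspidal automorphic representation of $\GL_n(\A_E)$ of type $a$, and let $b$ be any type interlacing $a$. Then there are infinitely many cohomological cuspidal automorphic representations $\Sigma$ of $\GL_{n-1}(\A_E)$ of type $b$ such that
$$L(\tfrac12,\Pi\times\Sigma^\vee)\neq0 .$$
If $\Pi^c\not\cong\Pi^\vee$, they can be chosen conjugate self-dual.
\end{thm}

A more precise statement, which prescribes supercuspidal components of $\Sigma$ and controls its ramification, is Thm.\ \ref{thm:precise}. Our method does not prescribe the central character of $\Sigma$. It thus settles the question for $\GL_{n-1}$, but not the variant for ${\rm PGL}_{n-1}$ in which \cite{PV} phrase it.

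The proof studies the period
$$\Lambda(\varphi)=\int_{\GL_{n-1}(F)\bs\GL_{n-1}(\A_F)}\varphi\begin{pmatrix}h&\\&1\end{pmatrix}dh,\qquad\varphi\in\Pi ,$$
which is a weighted first moment of central values over conjugate self-dual twists. Our first step evaluates it on translates of $\varphi$ by a large unipotent element $n(x)$ at a finite place. Translates of this kind are familiar from Venkatesh's work \cite{Ve}.

\begin{thm}\label{thm:intro2}
Let $\Pi$ be as in Thm.\ \ref{thm:main}, and let $v_1$ be a finite place of $F$ with $\Pi_{v_1}^c\not\cong\Pi_{v_1}^\vee$. For $\varphi\in\Pi$ and $x\in F_{v_1}$ with $|x|\to\infty$,
$$\Lambda(R(n(x))\varphi)=\ell(\varphi)+\omega(x)^{-1}\ell^-(R(w)\varphi)+O_\varphi(|x|^{-1/2}).$$
\end{thm}

Here $\omega$ is the central character and $w$ is a Weyl element. The linear forms $\ell$ and $\ell^-$ are the periods over the two opposite mirabolic subgroups of $\GL_n/F$. By Flicker's theory \cite{Fl1} they are Eulerian and represent the Asai $L$-values of $\Pi$ and $\Pi^\vee$ at $s=1$. See \S\ref{s:mirabolic} and Thm.\ \ref{thm:asymp}.

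The second step forces the twists to be cohomological. As in Grobner--Harris--Lapid \cite{GHL}, we use that the dimension of $\GL_{n-1}(\R)/{\rm O}(n-1)$ is the top degree of tempered cohomology of $\GL_{n-1}(\C)$. When the centre of $\GL_{n-1}$ is not divided out, this number is $n(n-1)/2$, which is also the bottom degree for $\GL_n(\C)$. A bottom-degree cocycle of $\Pi_v$ therefore gives a vector on which $\Lambda$ is the integral of a closed form. By Stokes' theorem, only twists of type $b$ contribute to this integral. It remains to show that $\ell$ does not vanish on the same vector. We deduce this in Thm.\ \ref{thm:arch} from Sun's theorem and from Beuzart-Plessis' work \cite{BP} on the Plancherel formula for $\GL_{n-1}(\R)\bs\GL_{n-1}(\C)$. (Cohomological test vectors for Asai integrals are also the subject of Lin--She \cite{LS}, whose results we do not use.)

We draw two consequences in \S\ref{s:conseq}. The cuspidal modular symbols for $\GL_n\times\GL_{n-1}$ detect every bottom-degree cuspidal class of $\GL_n/E$ (Cor.\ \ref{cor:symbols}). Moreover, for trivial coefficients, every Whittaker period is an alternating product of non-zero central $L$-values, up to an algebraic number and a constant depending only on $n$ and $E$ (Cor.\ \ref{cor:periods}).

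\section{Notation and conventions}

\subsection{Number fields}
We write $\A=\A_F$, and $\eta$ for the quadratic character attached to $E/F$. A place $v$ is always a place of $F$, and $E_v=E\otimes_FF_v$. For $v\mid\infty$ we fix an isomorphism $E_v\cong\C$. For finite $v$, we let $\cO_v$ be the ring of integers of $F_v$ and $\varpi_v$ a uniformizer. We fix non-trivial characters $\psi$ of $\A_E/(E+\A)$ and $\psi_F$ of $\A/F$.

\subsection{Groups}
Throughout, $n\geq3$ and $m=n-1$. Put $G_k=R_{E/F}\GL_k$ and $H_k=\GL_k/F\subset G_k$. We embed $G_m$ into $G_n$ by $g\mapsto{\rm diag}(g,1)$. Let $N_k\subset G_k$ be the upper unipotent subgroup and $N_k^H=N_k\cap H_k$. The character $\psi$ defines a generic character of $N_k(\A)$ in the usual way, and this character is trivial on $N_k^H(\A)$.

Let $P=H_m\ltimes U\subset H_n$ be the group of matrices with last row $e_n=(0,\dots,0,1)$. For a column vector $y$ of length $m$, let $u(y)\in U$ be the element with last column ${}^t({}^ty,1)$, so that $hu(y)h^{-1}=u(hy)$. Right translation is denoted by $R$, and $\varphi^\iota(g)=\varphi({}^tg^{-1})$.

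Let $[H_k]^1$ be the quotient by $H_k(F)$ of $\{h\in H_k(\A):|\det h|=1\}$. It has finite volume. For $t>0$ let $z_t\in H_m(F_\infty)$ be the scalar matrix, with the same positive entry at all archimedean places, such that $|\det z_t|=t$. The normalization of Haar measures is irrelevant, except that $U(F)\bs U(\A)$ has volume one and that we use the measure $dh\,d^\times t$ on $H_m(F)\bs H_m(\A)=[H_m]^1\times\{z_t\}$. For a bounded continuous function $\varphi$ on $H_n(F)\bs H_n(\A)$ we put
$$I(t,\varphi)=\int_{[H_m]^1}\varphi(hz_t)\,dh,\qquad
J(t,\varphi)=\int_{[H_m]^1}\int_{U(F)\bs U(\A)}\varphi(uhz_t)\,du\,dh .$$

\subsection{Principal series and coefficient modules}\label{s:coeff}
Let $\g_k$ be the Lie algebra of the real group $\GL_k(\C)$ and $K_k={\rm U}(k)$. Let $a=(a_1>\dots>a_k)$ be integers of the same parity. We denote by $\pi(a)$ the irreducible tempered representation of $\GL_k(\C)$ unitarily induced from the characters $(z/|z|)^{a_i}$.

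Let $\rho_k=(\frac{k-1}2,\dots,\frac{1-k}2)$, and let $M_a$ be the irreducible $\mathfrak{gl}_k$-module of highest weight $\lambda(a)=a/2-\rho_k$. Put
$$V(a)=M_a^\vee\otimes M_a,$$
with $X\in\g_k$ acting by $X$ on the first factor and by $\bar X$ on the second. This integrates to $\GL_k(\C)$. Indeed, if $\lambda(a)$ is half-integral, it is the twist of an algebraic representation by $\det/|\det|$. By \cite[III.3.3]{BW},
\begin{equation}\label{eq:cohom}
H^q(\g_k,K_k;\pi(a)\otimes V(a))\cong\textstyle\bigwedge^{q-k(k-1)/2}\C^k .
\end{equation}
The line in the bottom degree comes from $(\g_k,\R_+K_k)$-cohomology.

\begin{lem}\label{lem:unique}
Let $\tau$ be an irreducible unitary generic representation of $\GL_k(\C)$ with $H^*(\g_k,K_k;\tau\otimes V(a))\neq0$. Then $\tau\cong\pi(a)$.
\end{lem}
\begin{proof}
By \cite{Vo}, $\tau$ is fully induced from characters $(z/|z|)^{k_j}(z\bar z)^{s_j}$ with $|{\rm Re}\,s_j|<\frac12$. Wigner's lemma gives equalities of multisets $\{s_j+k_j/2\}=\{a_j/2\}$ and $\{s_j-k_j/2\}=\{-a_j/2\}$. Since the $a_j$ have the same parity, $2s_j\in\Z$. Hence $s_j=0$ and $\{k_j\}=\{a_j\}$.
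\end{proof}

\section{Facts on cuspidal automorphic representations}\label{s:cusp}

\subsection{Cohomological cusp forms}
A \emph{type} for $G_k$ is a family $a=(a_v)_{v\mid\infty}$ of sequences as in \S\ref{s:coeff}, all of whose entries have the same parity. A unitary cuspidal representation $\Pi$ of $G_k(\A)$ is \emph{cohomological of type $a$} if $\Pi_v\cong\pi(a_v)$ for all $v\mid\infty$. Then $\Pi$ is regular algebraic if $a$ has the parity of $k-1$, and $\Pi\otimes|\det|_E^{1/2}$ is regular algebraic otherwise. By Clozel's purity lemma \cite[Lem.\ 4.9]{Cl}, every regular algebraic cuspidal representation is a twist of such a $\Pi$ by a real power of $|\det|_E$.

We realize cuspidal representations on smooth cusp forms, not necessarily finite under the maximal compact subgroup at infinity. The Whittaker model of $\Pi_v$ is denoted by $\W(\Pi_v)$, and the Whittaker function of $\varphi$ by $W_\varphi$. For $\Pi$ on $G_n$, the expansion
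\begin{equation}\label{eq:fourier}
\varphi(g)=\sum_{\gamma\in N_m(F)\bs G_m(F)}W_\varphi(\gamma g)
\end{equation}
shows that $\varphi|_{G_m(\A)}$ depends only on $W_\varphi|_{G_m(\A)}$, and does so equivariantly.

\subsection{Growth}
Let $\varphi$ be a cusp form on $G_n(\A)$ with unitary central character. Then $\varphi$ and its derivatives are bounded, and rapidly decreasing on Siegel sets modulo the centre. If $p\in P(\A)$, the lattice $F^np$ contains the vector $e_n$ of height one. Reduction theory therefore gives
\begin{equation}\label{eq:decay}
|\varphi(p)|\ll_A|\det p|^{-A}\qquad(p\in P(\A),\ A>0).
\end{equation}
It is also standard that $\varphi$ and its derivatives are rapidly decreasing on $G_m(F)\bs G_m(\A)$, including in the central direction. In particular
$$\Lambda(\varphi)=\int_0^\infty I(t,\varphi)\,d^\times t$$
converges absolutely.

\subsection{Distinction}\label{s:dist}
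Let $v$ be finite. If an irreducible smooth representation $\tau$ of $G_k(F_v)$ has a non-zero $H_k(F_v)$-invariant linear form, then $\tau^c\cong\tau^\vee$. This is clear when $v$ splits in $E$, and is \cite[Prop.\ 12]{Fl2} otherwise.

In \S\ref{s:mirabolic} and \S\ref{s:asymp}, $\Pi$ is a cohomological cuspidal representation of $G_n(\A)$, and $v_1$ is a finite place with $\Pi_{v_1}^c\not\cong\Pi_{v_1}^\vee$. Thus
\begin{equation}\label{eq:nondist}
{\rm Hom}_{H_n(F_{v_1})}(\Pi_{v_1},\C)=0 .
\end{equation}
We write $\omega$ for the restriction to $\A^\times$ of the central character of $\Pi$. It is trivial on the positive real numbers at the archimedean places. So $\varphi\mapsto\int_{[H_n]^1}\varphi$ is $H_n(\A)$-invariant, and \eqref{eq:nondist} gives
\begin{equation}\label{eq:meanzero}
\int_{[H_n]^1}\varphi(h)\,dh=0\qquad\text{for all }\varphi\in\Pi .
\end{equation}
The same statements hold for $\Pi^\vee=\{\varphi^\iota:\varphi\in\Pi\}$.

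\section{The mirabolic period and the Asai $L$-function}\label{s:mirabolic}

This section is a variation on Flicker \cite{Fl1} and Gelbart--Jacquet--Rogawski \cite[\S2]{GJR}.

\subsection{Convergence}
The function $J(t,\varphi)$ is bounded, and by \eqref{eq:decay} it decreases rapidly as $t\to\infty$. Hence
$$Z(s,\varphi)=\int_0^\infty J(t,\varphi)\,t^{s-1}\,d^\times t$$
converges for ${\rm Re}\,s>1$.

\begin{lem}\label{lem:J}
For $\varphi\in\Pi$ one has $J(t,\varphi)\ll t^{1/2}$ as $t\to0$.
\end{lem}
\begin{proof}
For a Schwartz--Bruhat function $\Phi$ on $\A^n$ and ${\rm Re}\,s>1$, put
\begin{align*}
\Psi(s,\varphi,\Phi)&=\int_{P(F)\bs H_n(\A)}\varphi(g)\Phi(e_ng)|\det g|^s\,dg\\
&=\int_{H_n(F)\bs H_n(\A)}\varphi(g)\sum_{\xi\in F^n\smallsetminus0}\Phi(\xi g)\,|\det g|^s\,dg .
\end{align*}
Apply Poisson summation on the region $|\det g|\leq1$. The terms $\Phi(0)$ and $\hat\Phi(0)$ contribute nothing, by \eqref{eq:meanzero}. So $\Psi$ is entire. For a fixed finite part of $\Phi$, it is bounded on each vertical strip by a continuous seminorm of $\Phi_\infty$.

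Let $T$ be a finite set of places, containing the archimedean ones, outside which $\varphi$ is fixed by $H_n(\cO_v)$. Write $\bar u(y)={}^tu({}^ty)$ for a row vector $y$. By the Dixmier--Malliavin theorem \cite{DM}, $\varphi$ is a finite sum of vectors
$$\varphi'_\alpha=\int_{F_T^m}\alpha(y)R(\bar u(y))\varphi'\,dy,\qquad\alpha\in C_c^\infty(F_T^m),$$
where $\varphi'\in\Pi$ is again fixed by $H_n(\cO_v)$ for $v\notin T$. Choose $\theta\in C_c^\infty(F_T^\times)$ of integral one, supported on the units at the finite places. Let $\Phi_s$ be the characteristic function of $\cO_v^n$ at $v\notin T$. On $F_T^n$ define it by
$$\Phi_s\big(z\cdot(y,1)\big)=\theta(z)\,\omega(z)^{-1}|z|^{-ns}\alpha(y)\qquad(z\in F_T^\times,\ y\in F_T^m),$$
and by zero elsewhere. Its seminorms grow polynomially in $s$ on vertical strips.

A left Haar measure on $P$ is $|\det h|^{-1}du\,dh$, where $p=uh$. We integrate in the coordinates $g=pz\bar u(y)$ at the places in $T$, and use the Iwasawa decomposition elsewhere. This gives
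$$\Psi(s,\varphi',\Phi_s)=C\cdot L^T(ns,\omega)\,Z(s,\varphi'_\alpha)$$
with a constant $C>0$. As $n\geq3$, the function $L^T(ns,\omega)^{-1}$ is holomorphic and bounded on ${\rm Re}\,s\geq\frac12$. So $Z(s,\varphi)$ continues holomorphically to this half-plane, with polynomial growth on vertical strips.

If $D$ denotes differentiation along the one-parameter group $z_t$, then $Z(s,D\varphi)=(1-s)Z(s,\varphi)$. The degree of the polynomial bound above depends only on the strip, since the rapid decay of $\varphi'$ absorbs the growth of the theta series and a fixed seminorm of $\Phi_\infty$ suffices. Hence $Z(s,\varphi)$ decreases rapidly on vertical strips. Mellin inversion on the line ${\rm Re}\,s=\frac12$ proves the lemma.
\end{proof}

We may therefore define
$$\ell(\varphi)=Z(1,\varphi)=\int_0^\infty J(t,\varphi)\,d^\times t,\qquad\ell^-(\varphi)=\ell(\varphi^\iota).$$
For $p\in P(\A)$ we have $J(t,R(p)\varphi)=J(t|\det p|,\varphi)$. Thus $\ell$ is invariant under $P(\A)$, and $\ell^-$ is invariant under the transposed group ${}^tP(\A)$.

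\subsection{The Euler product}
For $W_v\in\W(\Pi_v)$ put
$$Z_v(s,W_v)=\int_{N_m^H(F_v)\bs H_m(F_v)}W_v(h)\,|\det h|^{s-1}dh .$$
Suppose that $W_\varphi=\otimes_vW_v$. Let $T$ be a finite set of places, containing the archimedean ones, outside which $E/F$, $\psi$ and $\Pi$ are unramified and $W_v$ is the normalized spherical vector. Flicker's unfolding and unramified computation (\cite{Fl1}, \cite[\S2]{GJR}) give, for ${\rm Re}\,s\gg0$ and suitable local measures,
\begin{equation}\label{eq:euler}
Z(s,\varphi)=\frac{L^T(s,\Pi,\As)}{L^T(ns,\omega)}\prod_{v\in T}Z_v(s,W_v).
\end{equation}
By Shahidi \cite[Thm.\ 5.1]{Sh}, applied to the Siegel parabolic of ${\rm U}(n,n)$, the partial Asai $L$-function has no zero at $s=1$. We obtain:

\begin{prop}\label{prop:ell}
Suppose that for every $v\in T$ the integral $Z_v(s,W_v)$ converges absolutely for ${\rm Re}\,s>0$, and that $Z_v(1,W_v)\neq0$. Then $\ell(\varphi)\neq0$.
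\end{prop}

\section{An asymptotic formula for the period $\Lambda$}\label{s:asymp}

In this section we write $v=v_1$. Let $E_{ij}$ be the matrix units. For $x\in F_v$ put $n(x)=1+xE_{mn}$ and $\bar n(x)=1+xE_{nm}$. Let $w\in H_n(F_v)$ be the block diagonal matrix with blocks $1_{n-2}$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\subsection{Comparison with the mirabolic period}

\begin{lem}\label{lem:slice}
Let $\varphi$ lie in $\Pi$ or $\Pi^\vee$. For all $t>0$ and $x\in F_v^\times$,
$$|I(t,R(n(x))\varphi)-J(t,\varphi)|\ll_\varphi t^{-1}|x|^{-m}.$$
\end{lem}
\begin{proof}
Choose $r\geq1$ such that $\varphi$ is fixed by $1+\varpi_v^rM_n(\cO_v)$. For $k\in1+\varpi_v^rM_m(\cO_v)$ and $y\in F_v^m$ we have $u(ky)=ku(y)k^{-1}$. Hence $I(t,R(u(y))\varphi)$ does not change when $y$ is replaced by $ky$. The orbit of $y_0={}^t(0,\dots,0,x)$ under these $k$ is the ball $B=y_0+x\varpi_v^r\cO_v^m$. Therefore
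$$I(t,R(n(x))\varphi)=\int_{[H_m]^1}\varphi_B(hz_t)\,dh,\qquad
\varphi_B(h):=\frac1{{\rm vol}(B)}\int_B\varphi(hu(y))\,dy .$$

For a row vector $\xi\in F^m$ and $g\in H_n(\A)$, let
$$\varphi_\xi(g)=\int_{F^m\bs\A^m}\varphi(u(y)g)\psi_F(-\xi y)\,dy.$$
Let $h\in H_m(\A)$. Then $\varphi_\xi(hu(y))=\psi_F(\xi hy)\varphi_\xi(h)$, and
$$\varphi(hu(y))=\sum_{\xi\in F^m}\varphi_\xi(h)\,\psi_F(\xi hy).$$
Since $\varphi$ is fixed by an open compact subgroup of $U(\A_f)$, the coefficient $\varphi_\xi(h)$ vanishes unless the finite part of $\xi h$ lies in a fixed compact set. Differentiating in $y$ at the archimedean places, and using that the derivatives of $\varphi$ are bounded, we also get $\varphi_\xi(h)\ll_A(1+\|(\xi h)_\infty\|)^{-A}$. Both statements are uniform in $h$ and $\xi$.

Averaging over $B$ removes every $\xi$ for which $(\xi h)_v$ does not lie in the annihilator of $x\varpi_v^r\cO_v^m$. This annihilator has volume $\ll|x|^{-m}$. So there is a non-negative function $\Phi_x$ on $\A^m$ with
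$$|\varphi_B(h)-\varphi_0(h)|\leq\sum_{\xi\neq0}\Phi_x(\xi h),\qquad\int_{\A^m}\Phi_x\ll|x|^{-m}.$$
As $m\geq2$, Siegel's mean value formula \cite[Ch.\ III]{We} applies. It states that
$$\int_{[H_m]^1}\sum_{\xi\neq0}\Phi_x(\xi hz_t)\,dh=C\,t^{-1}\int_{\A^m}\Phi_x,$$
where $C$ depends only on the measures. The integral of $\varphi_0(hz_t)$ over $[H_m]^1$ is $J(t,\varphi)$, and the lemma follows.
\end{proof}

\subsection{The two main terms}
The estimate just proved is useless for very small $t$. In that range we pass to the opposite unipotent subgroup.

\begin{thm}\label{thm:asymp}
For $\varphi\in\Pi$ and $|x|\to\infty$,
$$\Lambda(R(n(x))\varphi)=\ell(\varphi)+\omega(x)^{-1}\ell^-(R(w)\varphi)+O_\varphi(|x|^{-1/2}).$$
\end{thm}
\begin{proof}
The identity
$$\begin{pmatrix}1&x\\0&1\end{pmatrix}=\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix}\begin{pmatrix}1&0\\x&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}1&0\\x^{-1}&1\end{pmatrix}$$
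shows that $n(x)=x^{-1}h_x\,\bar n(x)\,w\,\bar n(x^{-1})$. Here $h_x={\rm diag}(x,\dots,x,x^2)\in H_m(F_v)$, so $|\det h_x|=|x|^n$. For large $|x|$ the element $\bar n(x^{-1})$ fixes $\varphi$. Put $\varphi'=(R(w)\varphi)^\iota\in\Pi^\vee$. Since $I(t,\phi)=I(t^{-1},\phi^\iota)$ for any $\phi$, we find
\begin{align*}
I(t,R(n(x))\varphi)&=\omega(x)^{-1}I\big(t|x|^n,R(\bar n(x))R(w)\varphi\big)\\
&=\omega(x)^{-1}I\big(t^{-1}|x|^{-n},R(n(-x))\varphi'\big).
\end{align*}
We use this for $t\leq t_0:=|x|^{-n/2}$ and obtain
\begin{multline*}
\Lambda(R(n(x))\varphi)=\int_{t_0}^\infty I(t,R(n(x))\varphi)\,d^\times t\\
+\omega(x)^{-1}\int_{t_0}^\infty I(t,R(n(-x))\varphi')\,d^\times t .
\end{multline*}
By Lem.\ \ref{lem:slice}, replacing the integrands by $J(t,\varphi)$ and $J(t,\varphi')$ causes an error $O(t_0^{-1}|x|^{-m})=O(|x|^{1-n/2})$. By Lem.\ \ref{lem:J}, extending the resulting integrals to $(0,\infty)$ causes an error $O(|x|^{-n/4})$. Both errors are $O(|x|^{-1/2})$, because $n\geq3$.
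\end{proof}

\subsection{The main terms do not cancel}

\begin{prop}\label{prop:nocancel}
Fix a vector $\varphi^{v}\in\otimes'_{v'\neq v}\Pi_{v'}$ and let $\mathcal V=\varphi^{v}\otimes\Pi_{v}\subset\Pi$. If $\ell$ is non-zero on $\mathcal V$, then so is $\Lambda$.
\end{prop}
\begin{proof}
Suppose that $\Lambda$ vanishes on $\mathcal V$. As $\omega$ is unitary, there is a sequence $x_j\in F_v^\times$ with $|x_j|\to\infty$ and $\omega(x_j)\to1$. The space $\mathcal V$ is stable under $H_n(F_v)$, so Thm.\ \ref{thm:asymp} gives $\ell=-\ell^-\circ R(w)$ on $\mathcal V$. Hence $\ell|_{\mathcal V}$ is invariant under both $P(F_v)$ and $w^{-1}\,{}^tP(F_v)\,w$.

The first group contains $H_m(F_v)$ and the elementary matrices $1+yE_{ij}$ with $i\neq n$. The second is the stabilizer of the $m$-th standard column vector, so it contains those with $j\neq m$. The only remaining elementary matrices are the $1+yE_{nm}$. Since $m\geq2$, these are commutators of $1+yE_{n1}$ and $1+E_{1m}$. So the two groups generate $H_n(F_v)$, and \eqref{eq:nondist} forces $\ell|_{\mathcal V}=0$.
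\end{proof}

\section{An archimedean test vector}\label{s:arch}

This section is local, at one archimedean place. We write $G=\GL_m(\C)$, $\g=\g_m$, $K=K_m$, $H=\GL_m(\R)$ and $K_H={\rm SO}(m)$. The upper unipotent subgroups of $G$ and $H$ are $N$ and $N^H$. Let
$$a_1>b_1>a_2>\dots>b_m>a_n,\qquad a_i\text{ odd},\quad b_j\text{ even},$$
and put $\pi=\pi(a)$, $\sigma=\pi(b)$. Generic representations are realized in their Whittaker models. Finally, let
$$d=\dim H/K_H=\tfrac12m(m+1)=\tfrac12n(n-1).$$
By \eqref{eq:cohom}, $d$ is the bottom degree for $\pi$ and the top degree for $\sigma$.

\subsection{The vector $W^\circ$}
The highest weights of \S\ref{s:coeff} satisfy
$$\lambda(a)_i-\lambda(b)_i=\tfrac12(a_i-b_i-1),\qquad\lambda(b)_i-\lambda(a)_{i+1}=\tfrac12(b_i-a_{i+1}-1).$$
These are non-negative integers. By the classical branching law there is a non-zero $G$-map $r:V(a)\to V(b)$, unique up to a scalar. The natural pairing $\tr:V(b)=M_b^\vee\otimes M_b\to\C$ is invariant under $\h$ and $K_H$.

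Let $\Omega\in C^d(\g_n,\R_+K_n;\pi\otimes V(a))$ be a cocycle which generates the bottom-degree cohomology. Restricting it to $\g$ and applying $r$ gives a cocycle
$$\Omega_0\in C^d(\g,K;\pi\otimes V(b)).$$
Fix a generator $X$ of the line $\bigwedge^d(\h/\fk_H)\subset\bigwedge^d(\g/\fk)$ and define
$$W^\circ=(1\otimes\tr)(\Omega_0(X))\in\pi .$$
This vector lies in the space $\pi_{\rm fin}$ of $K_n$-finite vectors.

Let $M$ be a $(\g,K)$-module and $\kappa:M\to\C$ an $\h$-invariant linear form. Restriction followed by $\kappa\otimes\tr$ is a map of complexes $C^*(\g,K;M\otimes V(b))\to C^*(\h,K_H;\C)$. The differential of the target is zero, since $(\h,\fk_H)$ is a symmetric pair. So $\gamma\mapsto(\kappa\otimes\tr)(\gamma(X))$ kills coboundaries and defines a linear form
$$\kappa_*:H^d(\g,K;M\otimes V(b))\to\C .$$
For every $(\g,K)$-map $\Theta:\pi_{\rm fin}\to M$ we then have
\begin{equation}\label{eq:stokes}
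\kappa(\Theta W^\circ)=\kappa_*[\Theta\Omega_0].
\end{equation}

\begin{prop}\label{prop:isolate}
Let $\tau$ be an irreducible unitary generic representation of $G$, and let $M$ be a direct sum of copies of its $(\g,K)$-module. If $\kappa(\Theta W^\circ)\neq0$ for some $\kappa$ and $\Theta$ as above, then $\tau\cong\sigma$.
\end{prop}
\begin{proof}
By \eqref{eq:stokes}, $H^d(\g,K;\tau\otimes V(b))\neq0$. Now apply Lem.\ \ref{lem:unique}.
\end{proof}

\subsection{The contribution of $\sigma$}
Let $B$ be the upper triangular subgroup of $G$ and $\delta$ its modulus character. On $B\cap H$, the character $\delta^{1/2}$ is the modulus character of $B\cap H$.

\begin{lem}\label{lem:top}
Let $\beta$ be a non-zero continuous $H$-invariant linear form on $\sigma$. Then $\beta_*$ is non-zero on the line $H^d(\g,K;\sigma\otimes V(b))$.
\end{lem}
\begin{proof}
By Aizenbud--Gourevitch \cite{AG}, $\beta$ is unique up to a scalar, so we may use any model. Realize $\sigma$ on the functions on $G$ which transform on the left under the character
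$$\chi(t)=\delta^{1/2}(t)\prod_i(t_i/|t_i|)^{b_i}=t^{\lambda(b)+2\rho_m}\,\bar t^{\,-\lambda(b)}$$
of $B$. As the $b_i$ are even, $\chi$ restricts to the modulus character of $B\cap H$. So $\beta_0(f)=\int_{K_H}f(k)\,dk$ is a continuous $H$-invariant linear form. It suffices to show that $(\beta_0)_*\neq0$.

Let $e^-\in M_b^\vee$ be a lowest weight vector and $e^+\in M_b$ a highest weight vector. Then $\tr(e^-\otimes e^+)\neq0$. Write $z_{ij}$ for the matrix entries, viewed as complex-valued linear forms on the real Lie algebra $\fb$, and consider
$$\gamma=\bigwedge_{i<j}z_{ij}\wedge\bigwedge_i{\rm Re}\,z_{ii}\otimes(e^-\otimes e^+).$$
The cochain $\bigwedge_{i<j}z_{ij}\otimes e^-\otimes e^+$ is a cocycle of the Lie algebra of $N$. Indeed, it has top degree in the holomorphic variables, and $e^+$ is killed by the antiholomorphic ones. The diagonal torus acts on it by $t^{-2\rho_m-\lambda(b)}\bar t^{\,\lambda(b)}=\chi(t)^{-1}$. The forms ${\rm Re}\,z_{ii}$ are closed. Hence $\gamma$ is a cocycle in $C^d(\fb,B\cap K;\chi\otimes V(b))$.

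By Shapiro's lemma \cite[III.2.5]{BW}, there is a cocycle $\tilde\gamma\in C^d(\g,K;\sigma\otimes V(b))$ which gives $\gamma$ after restriction to $\fb$ and evaluation at the identity. The function $f=(1\otimes\tr)(\tilde\gamma(X))$ is right $K_H$-invariant, because $X$ and $\tr$ are $K_H$-invariant. So $\beta_0(f)$ is a positive multiple of $f(1)$. Under $\h/\fk_H\cong\fb\cap\h$ we have $f(1)=\tr(\gamma(X))$. This is non-zero, because the $d$ linear forms occurring in $\gamma$ are coordinates on $\fb\cap\h$.
\end{proof}

Since $\pi$ is tempered, every $W\in\pi$ satisfies the standard estimate (\cite[\S15.2]{Wa}, \cite[\S2.14]{BP})
\begin{equation}\label{eq:gauge}
|W(tk)|\ll_A\delta^{1/2}(t)\,(1+\|\log t\|)^{A_0}\prod_{i=1}^m\frac{y_i^{\,i}}{(1+y_i)^{A}}
\end{equation}
for some $A_0$ and all $A$. Here $k\in K$, $t={\rm diag}(t_1,\dots,t_m)$ has positive entries, $y_i=t_i/t_{i+1}$ and $t_{n}=1$. The factor $\prod y_i^{\,i}=\det t$ is the quotient of the square roots of the modulus characters for $\GL_n(\C)$ and for $G$. In particular $Z_v(s,W)$ converges absolutely for ${\rm Re}\,s>0$.

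For an irreducible tempered representation $\tau$ of $G$, the same estimate shows that the central Rankin--Selberg integral
$$\langle W,W'\rangle=\int_{N\bs G}W(g)\overline{W'(g)}\,dg\qquad(W\in\pi,\ W'\in\tau)$$
converges. It is a non-zero continuous $G$-invariant pairing \cite{Ja}. We equip $\tau$ with the invariant inner product given by integration over the mirabolic subgroup of $G$ modulo $N$. Let $\mathcal B(\tau)$ be an orthonormal basis adapted to the $K$-types. For $K$-finite $W$ the sum
$${\rm pr}_\tau(W)=\sum_{e\in\mathcal B(\tau)}\langle W,e\rangle\,e$$
is finite. It defines a $(\g,K)$-map from $\pi_{\rm fin}$ to the $K$-finite vectors of $\tau$.

\begin{lem}\label{lem:sun}
For $\beta$ as in Lem.\ \ref{lem:top}, one has $\beta({\rm pr}_\sigma W^\circ)\neq0$.
\end{lem}
\begin{proof}
Sun's theorem for complex groups \cite[\S6]{Sun} states that the Rankin--Selberg pairing and $r$ induce a non-zero pairing
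\begin{multline*}
H^d(\g_n,\R_+K_n;\pi\otimes V(a))\times H^{d-m}(\g,\R_+K;\sigma^\vee\otimes V(b)^\vee)\\
\longrightarrow H^{m^2}(\g,K;\C)=\C .
\end{multline*}
(It is stated for algebraic coefficients. If $\lambda(a)$ is half-integral, twist $\pi$ and $\sigma$ by $\det/|\det|$, and the coefficients by the inverse character. This does not change the pairing.) On the generator $[\Omega]$, the pairing is the cup product with $[{\rm pr}_\sigma\Omega_0]$. So this class in $H^d(\g,K;\sigma\otimes V(b))$ is non-zero. The claim follows from \eqref{eq:stokes} and Lem.\ \ref{lem:top}.
\end{proof}

\subsection{A result of Beuzart-Plessis}
For $f\in C_c^\infty(G)$ put $f^*(g)=\overline{f(g^{-1})}$ and
$$W_f(g,x)=\int_Nf(g^{-1}ux)\psi(u)^{-1}du .$$
Then, for any Whittaker function $W$ on $G$,
$$(W*f)(x):=\int_GW(g)f(g^{-1}x)\,dg=\int_{N\bs G}W(g)W_f(g,x)\,dg .$$
Assume that $f$ is right $K$-finite. Up to a positive constant, the component of $W_f$ at a tempered $\tau$ in the Whittaker--Plancherel formula is the finite sum
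$$W_{f,\tau}(g,x)=\sum_{e\in\mathcal B(\tau)}\overline{(e*f^*)(g)}\,e(x).$$
For $W'\in\tau$, let $\beta(W')$ be the integral of $W'$ over the mirabolic subgroup of $H$ modulo $N^H$.

Let $\mathcal T$ be the image of the tempered dual of the quasi-split unitary group in $m$ variables under base change to $G$. Here one takes stable base change for odd $m$ and unstable base change for even $m$. The images of the discrete series are the $\pi(b')$ with $b'$ even, so $\sigma\in\mathcal T$. We use the following results of \cite[\S2.14 and \S\S4.2--4.3]{BP}; see also the outline in \S1.1 there.

\begin{thm}[Beuzart-Plessis]\label{thm:BP}
There is a complex measure $\nu$ of polynomial growth on $\mathcal T$ with the following properties.
\begin{enumerate}
\item For $\tau\in\mathcal T$, $\beta$ is a non-zero continuous $H$-invariant linear form on $\tau$.
\item For all $f$ as above and all $g\in G$,
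$$\int_{N^H\bs H}W_f(g,h)\,dh=\int_{\mathcal T}\beta(W_{f,\tau}(g,\cdot))\,d\nu(\tau).$$
\item The map $\tau\mapsto W_{f,\tau}$ is a Schwartz function with values in the weak Harish-Chandra Schwartz space of Whittaker functions on $G\times G$. In particular, for some $A_0$,
$$|\beta(W_{f,\tau}(tk,\cdot))|\leq C_f(\tau)\,\delta^{1/2}(t)(1+\|\log t\|)^{A_0},$$
where $C_f(\tau)$ is rapidly decreasing in $\tau$.
\item The base change of a discrete series has non-zero mass for $\nu$.
\end{enumerate}
\end{thm}

The mass in (4) is a non-zero multiple of the adjoint $\gamma$-factor of the discrete series at $s=0$.

\subsection{Non-vanishing of the local Asai integral}

\begin{thm}\label{thm:arch}
$Z_v(1,W^\circ)=\int_{N^H\bs H}W^\circ(h)\,dh$ is non-zero.
\end{thm}
\begin{proof}
Let $W\in\pi$, and let $f\in C_c^\infty(G)$ be right $K$-finite. By Thm.\ \ref{thm:BP}\,(2),
\begin{align*}
Z_v(1,W*f)&=\int_{N\bs G}W(g)\int_{N^H\bs H}W_f(g,h)\,dh\,dg\\
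&=\int_{\mathcal T}\sum_{e\in\mathcal B(\tau)}\langle W,e*f^*\rangle\,\beta(e)\,d\nu(\tau)
=\int_{\mathcal T}\beta({\rm pr}_\tau(W*f))\,d\nu(\tau).
\end{align*}
The first interchange of integrals is allowed because \eqref{eq:gauge} holds uniformly for the translates of $W$ by a compact set. The second is allowed by \eqref{eq:gauge} and Thm.\ \ref{thm:BP}\,(3). The last equality is the invariance of $\langle\,,\rangle$.

By \cite{DM}, $W^\circ$ is a finite sum of vectors $W*f$ with $W\in\pi$ and $f\in C_c^\infty(G)$. Convolving on the right with the idempotent of the $K$-types of $W^\circ$, we may take the $f$ to be right $K$-finite. Hence
$$Z_v(1,W^\circ)=\int_{\mathcal T}\beta({\rm pr}_\tau W^\circ)\,d\nu(\tau).$$
By Prop.\ \ref{prop:isolate} and Thm.\ \ref{thm:BP}\,(1), the integrand vanishes for every $\tau\not\cong\sigma$. So the integral equals $\nu(\{\sigma\})\,\beta({\rm pr}_\sigma W^\circ)$. This is non-zero by Thm.\ \ref{thm:BP}\,(4) and Lem.\ \ref{lem:sun}.
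\end{proof}

\section{A non-vanishing result for the Rankin--Selberg $L$-function}

\subsection{Conjugate self-dual twists with prescribed local behaviour}

\begin{thm}\label{thm:precise}
Let $n\geq3$. Let $\Pi$ be a cohomological cuspidal representation of $G_n(\A)$ of odd type $a$, and let $b$ interlace $a$. Let $v_1$ be a finite place with $\Pi_{v_1}^c\not\cong\Pi_{v_1}^\vee$. Let $S$ be a non-empty finite set of finite places which split in $E$, with $v_1\notin S$. For each $v\in S$ let $\rho_v$ be an irreducible supercuspidal representation of $\GL_{m}(F_v)$. Then there is a cuspidal automorphic representation $\Sigma$ of $G_m(\A)$ such that
\begin{enumerate}
\item $\Sigma$ is cohomological of type $b$, and $\Sigma^c\cong\Sigma^\vee$;
\item for $v\in S$, $\Sigma_v$ is an unramified twist of $\rho_v\otimes\rho_v^\vee$;
\item $\Sigma$ is unramified at all finite places outside $S\cup\{v_1\}$;
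\item $L(\frac12,\Pi\times\Sigma^\vee)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the local vectors.} Let $T$ be a finite set containing $S$, $v_1$, the archimedean places, and all places where $E/F$, $\psi$ or $\Pi$ ramifies. For $v\notin T$ let $W_v$ be the normalized spherical vector. For $v\mid\infty$ let $W_v$ be the vector $W^\circ$ attached to $(a_v,b_v)$ in \S\ref{s:arch}. At a finite place, the restrictions to $G_m(F_v)$ of the elements of $\W(\Pi_v)$ include all of $C_c^\infty(N_m(F_v)\bs G_m(F_v),\psi_v)$, by Gelfand--Kazhdan \cite{GK}. We use this at the finite places of $T$.

Let $v\in S$. Then $G_m(F_v)=\GL_m(F_v)^2$, the subgroup $H_m(F_v)$ is the diagonal, and $\psi_v=\psi'\otimes\bar\psi'$ for a character $\psi'$ of $F_v$. The representation $\rho_v$ is generic, so it is a quotient of the space of $\psi'$-Whittaker functions on $\GL_m(F_v)$ with compact support modulo the unipotent subgroup. Hence the component of this space in the Bernstein block of $\rho_v$ contains a function $\xi\neq0$. Choose $W_v$ with restriction $\xi\otimes\bar\xi$. This function lies in the block of $\rho_v\otimes\rho_v^\vee$, and $Z_v(1,W_v)=\int|\xi|^2>0$.

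Let $v\in T\smallsetminus S$ be finite, and let $\mathcal K_v\subset G_m(F_v)$ be the standard maximal compact subgroup. Choose a diagonal $t\in H_m(F_v)$ such that $\psi_v$ is trivial on $N_m(F_v)\cap t\mathcal K_vt^{-1}$. Let $W_v$ restrict to the function supported on $N_m(F_v)t\mathcal K_v$ with $W_v(utk)=\psi_v(u)$. By the Iwasawa decomposition of $H_m(F_v)$, and since $\psi_v$ is trivial on $N_m^H(F_v)$, this function takes only the values $0$ and $1$ on $H_m(F_v)$. So $Z_v(1,W_v)>0$.

\emph{Step 2: a non-zero period.} By Thm.\ \ref{thm:arch} and Prop.\ \ref{prop:ell}, $\ell$ does not vanish on the cusp form with Whittaker function $\otimes_vW_v$. By Prop.\ \ref{prop:nocancel}, we can change $W_{v_1}$, and no other component, so that the resulting cusp form $\varphi$ satisfies $\Lambda(\varphi)\neq0$.

\emph{Step 3: the spectral expansion.} Put
$$\varphi^\flat(g)=\int_0^\infty\varphi(gz_t)\,d^\times t\qquad(g\in G_m(\A)).$$
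This function on $Y=\{z_t\}G_m(F)\bs G_m(\A)$ is rapidly decreasing, together with its derivatives. Let $v\in S$. By \eqref{eq:fourier}, the $G_m(F_v)$-module generated by $\varphi^\flat$ lies in the supercuspidal block of $\rho_v\otimes\rho_v^\vee$. Its Jacquet modules vanish, so $\varphi^\flat$ is cuspidal. Thus $\varphi^\flat$ is a smooth vector of $L^2_{\rm cusp}(Y)$, and we may write
$$\varphi^\flat=\sum_\Sigma\varphi_\Sigma,$$
where $\varphi_\Sigma$ is the orthogonal projection onto the cuspidal representation $\Sigma$.

This expansion converges uniformly. Indeed, by \cite{DM}, $\varphi^\flat$ is a finite sum of convolutions of elements of $L^2_{\rm cusp}(Y)$ with test functions. Each such convolution operator commutes with the projections and is bounded from $L^2_{\rm cusp}(Y)$ to $L^\infty(Y)$. Writing $\mathcal P$ for integration over $[H_m]^1$, we obtain
$$0\neq\Lambda(\varphi)=\mathcal P(\varphi^\flat)=\sum_\Sigma\mathcal P(\varphi_\Sigma).$$
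Fix $\Sigma$ with $\mathcal P(\varphi_\Sigma)\neq0$.

\emph{Step 4: the properties of $\Sigma$.} The linear form $\mathcal P$ on $\Sigma$ is non-zero and $H_m(\A)$-invariant. By \S\ref{s:dist} and strong multiplicity one, $\Sigma^c\cong\Sigma^\vee$. The projection onto $\Sigma$ is $G_m(\A)$-equivariant, so \eqref{eq:fourier} and the choices in Step 1 give (2) and (3).

Let $v\mid\infty$. For $W\in(\Pi_v)_{\rm fin}$, let $\varphi_W$ be the cusp form obtained from $\varphi$ by replacing $W_v$ with $W$. Then $\Theta(W)=(\varphi_W)_\Sigma$ defines a $(\g_m,K_m)$-map into the space of vectors of $\Sigma$ which are finite under the maximal compact subgroup at infinity. This space is a direct sum of copies of the $(\g_m,K_m)$-module of $\Sigma_v$, and $\Sigma_v$ is unitary and generic. We have $\mathcal P(\Theta W^\circ)=\mathcal P(\varphi_\Sigma)\neq0$. So Prop.\ \ref{prop:isolate} gives $\Sigma_v\cong\pi(b_v)$, which proves (1).

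Finally, up to a positive constant,
$$\int_{G_m(F)\bs G_m(\A)}\varphi(g)\overline{\varphi_\Sigma(g)}\,dg=\|\varphi_\Sigma\|^2\neq0 .$$
The left-hand side is the value at $s=\frac12$ of a global Rankin--Selberg integral for $\Pi\times\Sigma^\vee$. Such an integral is the product of the complete $L$-function and an entire function (\cite{JPSS}, \cite{Ja}). This proves (4). The archimedean factors are finite and non-zero at $\frac12$, because $\Pi_\infty$ and $\Sigma_\infty$ are tempered. So (4) holds for the finite part $L_f$ of the $L$-function as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose first that $\Pi^c\not\cong\Pi^\vee$ and that $a$ is odd. By strong multiplicity one there is a finite place $v_1$ with $\Pi_{v_1}^c\not\cong\Pi_{v_1}^\vee$. Apply Thm.\ \ref{thm:precise} with $S$ consisting of one split place $v$. The group $\GL_m(F_v)$ has infinitely many supercuspidal representations up to unramified twist. So we obtain infinitely many conjugate self-dual $\Sigma$.

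The other cases follow from the identity
$$L(s,(\Pi\otimes\mu)\times\Sigma^\vee)=L(s,\Pi\times(\Sigma\otimes\mu^{-1})^\vee)$$
for Hecke characters $\mu$ of $E$. If $\Pi^c\not\cong\Pi^\vee$ and $a$ is even, let $\mu$ be a unitary extension of $\eta$ to $E^\times\bs\A_E^\times$. Then $\mu^c=\mu^{-1}$, and each archimedean component of $\mu$ is an odd power of $z/|z|$. Twisting by $\mu$ reverses the parities of both types. It preserves interlacing, and it does not affect conjugate self-duality. So the first case applies to $\Pi\otimes\mu$.

If $\Pi^c\cong\Pi^\vee$, take $\mu$ of finite order with $(\mu\mu^c)^n\neq1$. Then $\Pi\otimes\mu$ has type $a$, and its central character shows that it is not conjugate self-dual. The preceding cases apply to it. \qed

\section{Consequences for modular symbols and Whittaker periods}\label{s:conseq}

\subsection{Modular symbols}
Put $q_k=[F:\Q]\,k(k-1)/2$ and $V(a)=\otimes_{v\mid\infty}V(a_v)$. By \eqref{eq:cohom} and Lem.\ \ref{lem:unique}, the cuspidal cohomology of $G_n$ with coefficients in $V(a)$ begins in degree $q_n$. In this degree it is
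$$H^{q_n}_{\rm cusp}(G_n,V(a))\cong\bigoplus_{\Pi\text{ of type }a}\Pi_f .$$
Let $b$ interlace $a$. We restrict a cuspidal differential form to the locally symmetric space of $G_m$, without dividing by the centre; this space has dimension $q_n+q_m$. Multiplying by a cuspidal form of $G_m$ and integrating gives the modular symbol pairing
$$H^{q_n}_{\rm cusp}(G_n,V(a))\times H^{q_m}_{\rm cusp}(G_m,V(b)^\vee)\longrightarrow\C .$$

\begin{cor}\label{cor:symbols}
Every non-zero class in $H^{q_n}_{\rm cusp}(G_n,V(a))$ has a $G_n(\A_f)$-translate which pairs non-trivially with $H^{q_m}_{\rm cusp}(G_m,V(b)^\vee)$.
\end{cor}
\begin{proof}
The classes without such a translate form a $G_n(\A_f)$-submodule. The $\Pi_f$ are irreducible and pairwise non-isomorphic. So if this submodule is non-zero, it contains some $\Pi_f$. Choose $\Sigma$ for this $\Pi$ as in Thm.\ \ref{thm:main}. On $\Pi_f\times\Sigma_f^\vee$ the pairing is the product of $L_f(\frac12,\Pi\times\Sigma^\vee)$, the normalized local Rankin--Selberg forms at the finite places, and the archimedean pairings recalled in Lem.\ \ref{lem:sun}. All of these are non-zero, which is a contradiction.
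\end{proof}

\subsection{Whittaker periods}
We now take trivial coefficients, and fix generators of the bottom-degree relative Lie algebra cohomology. For a cuspidal representation $\Pi_k$ of $G_k(\A)$ which is cohomological for trivial coefficients, let $p(\Pi_k)\in\C^\times/\overline\Q^\times$ be its bottom-degree Whittaker period. It compares the rational structures on the Whittaker model and on cohomology. By Raghuram \cite[Thm.\ 1.1]{Ra}, there are constants $c_k\in\C^\times$, depending only on $k$, $E$ and these generators, such that
$$L_f(\tfrac12,\Pi_k\times\Pi_{k-1})\in\overline\Q\cdot c_k\,p(\Pi_k)\,p(\Pi_{k-1}).$$

\begin{cor}\label{cor:periods}
Let $\Pi_n$ be a cuspidal representation of $\GL_n(\A_E)$ which is cohomological for trivial coefficients. Then there are such representations $\Pi_k$ of $\GL_k(\A_E)$, for $1\leq k<n$, with $L_f(\frac12,\Pi_k\times\Pi_{k-1})\neq0$ for $2\leq k\leq n$. For any such chain,
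$$p(\Pi_n)\ \sim_{\overline\Q^\times}\ C_n\prod_{k=2}^nL_f(\tfrac12,\Pi_k\times\Pi_{k-1})^{(-1)^{n-k}},$$
where $C_n$ is independent of the representations, and $\sim_{\overline\Q^\times}$ denotes equality up to a non-zero algebraic factor.
\end{cor}
\begin{proof}
Construct $\Pi_{n-1},\dots,\Pi_2$ successively by Thm.\ \ref{thm:main}, taking $\Sigma^\vee$ at each step. By Rohrlich's theorem \cite{Ro} there is a finite order character $\Pi_1$ with $L_f(\frac12,\Pi_2\otimes\Pi_1)\neq0$. The algebraic factors in Raghuram's relations are then all non-zero. Moreover, the class of $p(\Pi_1)$ does not depend on $\Pi_1$. Taking the alternating product of the relations gives the formula.
\end{proof}

\end{document}
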